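\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\sqrt{-1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\nd}{nd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{prob}[prop]{Problem}
\theoremstyle{remark}
\newtheorem{rk}[prop]{Remark}

\title[The hard Lefschetz property of nef classes]{A Nakai--Moishezon type criterion for the hard Lefschetz property on compact K\"ahler manifolds}
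\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The hard Lefschetz theorem can fail on the boundary of the K\"ahler cone. De Cataldo--Migliorini \cite{dCM02} showed that it holds for a semiample line bundle exactly when the associated morphism is semismall. We prove a numerical criterion valid for every nef class $\al$ on every compact K\"ahler $n$-fold: the hard Lefschetz theorem and the Hodge--Riemann relations hold if and only if $\al$ has numerical dimension at least $2\dim V-n$ on each subvariety $V$. More generally, we show in all degrees that the kernel of a product of nef classes is carried by subvarieties on which a numerical dimension is too small. In the proof, singular subsolutions of the $J$-equation take the place of hyperplane sections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a connected compact K\"ahler manifold of dimension $n$, let $\omega$ be a K\"ahler class, and let $\al$ be a real $(1,1)$-class. We take cohomology with complex coefficients. The class $\al$ has the \emph{hard Lefschetz property} if
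\[
\al^{n-k}\colon H^k(X)\longrightarrow H^{2n-k}(X)
\]
is bijective for $0\leq k\leq n$. For $p+q=k$, put $\e_{p,q}:=(\ii)^{p-q}(-1)^{k(k-1)/2}$. The class $\al$ satisfies the \emph{Hodge--Riemann relations} if
\begin{equation}\label{HR}
\e_{p,q}\int_X\al^{n-k}\,\ga\,\bar\ga>0
\end{equation}
for all $p+q=k\leq n$ and all nonzero $\ga\in H^{p,q}(X)$ with $\al^{n-k+1}\ga=0$.

K\"ahler classes have both properties. Their limits, the nef classes, may have neither. The way in which the properties fail governs the topology of holomorphic maps \cite{dCM02,dCM05} and the equality cases of the Khovanskii--Teissier inequalities. After determining the extremals of the Alexandrov--Fenchel inequality for polytopes, Shenfeld--van Handel \cite[Section 16]{SvH23} asked for the algebraic counterpart, which concerns cohomology of degree two. Hu--Xiao and Hu--Shang--Xiao \cite{HX22,HSX23} proposed the following problem in all degrees, on projective and on compact K\"ahler manifolds (see \cite[Sections 1.1 and 1.3]{HX25}).

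\begin{prob}\label{problem}
Characterize numerically the nef classes, and the products of nef classes, for which the hard Lefschetz theorem holds. Describe the kernel when it fails.
\end{prob}

The model for an answer is the following theorem.

\begin{thm}[de Cataldo--Migliorini \cite{dCM02}]\label{dCM}
Let $f\colon X\to B$ be a morphism from a projective manifold to a projective variety, and let $A$ be an ample class on $B$. Then $f^*A$ has the hard Lefschetz property if and only if $f$ is semismall, that is, $\dim f(V)\geq 2\dim V-n$ for every subvariety $V\subset X$.
\end{thm}

Hu--Shang--Xiao \cite{HSX23} extended the sufficiency to products of free line bundles, and Hu--Xiao \cite{HX22} treated complex tori. In degree two, the kernel of a supercritical product of nef classes was conjectured to be spanned by divisors \cite[Section 1.2]{HX25}. Special cases were obtained in \cite{HX23,HX25}, and Hu \cite{Hu26} recently proved the conjecture on projective manifolds. See also \cite{LZ26} for nef vector bundles.

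A general nef class defines no morphism and need not contain a semipositive form \cite[Example 1.7]{DPS94}. Moreover, a general K\"ahler manifold has no hyperplane sections. Our main theorem shows that the criterion of Theorem \ref{dCM} nevertheless survives, and settles the first part of Problem \ref{problem} for a single class. Subvarieties are always closed, reduced and irreducible, and $X$ itself is one of them.

\begin{thm}\label{main}
Let $X$ be a connected compact K\"ahler manifold of dimension $n$, $\omega$ a K\"ahler class and $\al$ a nef class on $X$. The following are equivalent:
\begin{enumerate}
\item every subvariety $V\subset X$ of dimension $m>n/2$ satisfies
\[
\int_V\al^{2m-n}\,\omega^{n-m}>0;
\]
\item $\al$ has the hard Lefschetz property;
\item $\al$ satisfies the Hodge--Riemann relations.
\end{enumerate}
\end{thm}

Thus the hard Lefschetz property need only be tested on fundamental classes of subvarieties. We deduce this from a description of the kernels. For a subvariety $V$ of dimension $m$, put
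\[
c_V:=n-m,\qquad \nd(\al,V):=\max\Big\{0\leq j\leq m \Bigm| \int_V\al^j\omega^{m-j}>0\Big\}.
\]
Fix a resolution $\pi_V\colon\hat V\to V\subset X$ with $\hat V$ compact K\"ahler, taking $\pi_X$ to be the identity. Let $\pi_{V*}\colon H^k(\hat V)\to H^{k+2c_V}(X)$ be the Gysin map. We use one letter for a class and its pull-backs.

\begin{thm}\label{kernel}
Let $\al$ be a nef class on a connected compact K\"ahler manifold $X$. There is a finite family $\cS$ of subvarieties such that, for all $k\geq0$ and $d\geq1$,
\[
\ker\big(\al^d\,|\,H^k(X)\big)=\sum_V\pi_{V*}\ker\big(\al^d\,|\,H^{k-2c_V}(\hat V)\big),
\]
where the sum is over those $V\in\cS$ with $2c_V\leq k$ and $\nd(\al,V)+2c_V<d+k$.
\end{thm}

As a first consequence, the numerical version of the defect of semismallness can be read off from the cohomology ring.

\begin{cor}\label{defect}
Let $\al$ be nef and let $s$ be an integer. Then $\al^d$ is injective on $H^k(X)$ for all $k\geq0$, $d\geq1$ with $k+d\leq s$ if and only if
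\[
s\leq\min_{V\subset X}\big(\nd(\al,V)+2c_V\big).
\]
\end{cor}

We turn to products. Given nef classes $\al_1,\dots,\al_d$ and a nonempty subset $I\subset\{1,\dots,d\}$, write $\al_I:=\sum_{i\in I}\al_i$. Call a subvariety $V$ \emph{$k$-deficient} if $2c_V\leq k$ and
\[
\nd(\al_I,V)+2c_V<|I|+k\quad\text{for some nonempty } I.
\]

\begin{cor}\label{mixed}
Let $\al_1,\dots,\al_d$ be nef classes on a connected compact K\"ahler manifold $X$ of dimension $n$. Put $\Omega:=\al_1\cdots\al_d$ and let $k\geq0$.
\begin{enumerate}
\item The kernel of $\Omega$ on $H^k(X)$ is contained in the sum of the spaces $\pi_{V*}H^{k-2c_V}(\hat V)$ over the $k$-deficient subvarieties $V$.
\item Suppose that no subvariety of codimension less than $k/2$ is $k$-deficient. If $k$ is odd, the kernel is zero. If $k$ is even, it is spanned by the classes $[V]$ of the subvarieties of codimension $k/2$ with $\Omega\cdot[V]=0$.
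\item Suppose that $d=n-k$ and that no subvariety is $k$-deficient. Then $\Omega\colon H^k(X)\to H^{2n-k}(X)$ is bijective, and $\e_{p,q}\int_X\Omega\,\ga\,\bar\ga>0$ for all $p+q=k$ and all nonzero $\ga\in H^{p,q}(X)$ with $\omega\,\Omega\,\ga=0$.
\end{enumerate}
\end{cor}

For $k=2$ and $d=n-2$, the hypothesis in (2) is the supercritical condition $\nd(\al_I,X)\geq|I|+2$. So (2) extends Hu's theorem \cite[Theorem 1.10]{Hu26} to all degrees and all compact K\"ahler manifolds. The hypothesis cannot be dropped. If $X=S\times\mathbb P^1$ and $\al_1$ is pulled back from a K\"ahler class on a surface $S$, then $\al_1$ kills no prime divisor, yet its kernel on $H^2(X)$ has dimension $b_2(S)-1$. Here $X$ itself is $2$-deficient. When $X$ is $k$-deficient, Corollary \ref{mixed} gives no information in degree $k$.

Our strategy comes from Chu--Lee--Takahashi's criterion for the deformed Hermitian--Yang--Mills equation \cite{CLT24}, which builds on Demailly--P\u aun \cite{DP04}, Chen \cite{Che21} and Song \cite{Son20}. One works on the resolution of a single subvariety, uses mass concentration to turn intersection numbers into a subsolution in the sense of currents, and regularizes it away from a smaller subvariety. The smaller subvariety is handled by induction, and no constant has to be uniform in the subvariety.

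Two new points are needed here. First, we must find an equation. If $\al$ has numerical dimension $\nu$ on an $m$-fold, the constant of the $J$-equation for the pair $(\al+\eta\omega,\eta\omega)$ tends to $m-\nu$ as $\eta\to0$. We show that a subsolution with constant less than $m-\nu+1$ bounds the failure of the hard Lefschetz property, modulo its poles, just as fibres of dimension $m-\nu$ would (Proposition \ref{generic}). Second, semismallness is not a pointwise condition, so we do not glue the subsolutions belonging to different subvarieties. The induction is carried out instead on the graded pieces of a filtration of cohomology, which is the perverse filtration when $\al$ is semiample.

The other ingredients are known. We use mass concentration in the dual form due to Chiose \cite{Chi16} and Popovici \cite{Pop16}, which rests on Lamari's lemma \cite{Lam99}. That Demailly's approximation \cite{Dem92} preserves subsolutions of the $J$-equation is due to Liu \cite{Liu26}; see also Chen--Liu--Nie--Qu \cite[Section 3]{CLNQ26}. We include a proof of the resulting Theorem \ref{subsolution} but claim no novelty for it. The properties of the filtration come from the theory of nilpotent orbits \cite{CK82,CKS87,KK87,Cat08}; an algebraic treatment is given in \cite{AHL25}. Applying the Hodge--Riemann relations on each component of an effective divisor is a device of McMullen \cite{McM93}. A passage from single classes to products, for abstract Lefschetz modules, appears in \cite{Hu26}.

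Section \ref{prelim} introduces the filtration and derives Theorem \ref{main} and the corollaries from Theorem \ref{kernel}. In Section \ref{resolution} we formulate the statement to be proved by induction and establish an inequality of Hodge--Riemann type on the graded pieces. Section \ref{mass} constructs the subsolution as a current and regularizes it on coordinate balls, and Section \ref{gluing} patches the local potentials. The induction is carried out in Section \ref{completion}.

\section{Preliminaries}\label{prelim}

Throughout, $Y$ denotes a connected compact K\"ahler manifold of dimension $m$.

\begin{lem}\label{nef products}
Let $\be_1,\dots,\be_j$ $(j\leq m)$ and $\xi$ be nef classes on $Y$ with $\int_Y\xi^m>0$. Then $\be_1\cdots\be_j\neq0$ if and only if $\int_Y\be_1\cdots\be_j\,\xi^{m-j}>0$.
\end{lem}

\begin{proof}
Only the forward implication needs proof. Let $\ka$ be a K\"ahler class. For $t>0$ the class $\prod_i(\be_i+t\ka)$ contains a product of K\"ahler forms, whose mass tends to $\int_Y\be_1\cdots\be_j\ka^{m-j}$ as $t\to0$. Hence this number is positive if $\be_1\cdots\be_j\neq0$. By \cite[Theorem 0.5]{DP04}, a nef class of positive volume is big, so $\xi-\delta\ka$ is pseudoeffective for some $\delta>0$. A pseudoeffective class has nonnegative intersection with any $m-1$ nef classes. Replacing one factor at a time gives
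\[
\int_Y\be_1\cdots\be_j\,\xi^{m-j}\geq\delta^{m-j}\int_Y\be_1\cdots\be_j\,\ka^{m-j}>0.\qedhere
\]
\end{proof}

Taking $\xi=\pi_V^*\omega$, we see that $\nd(\al,V)$ is the largest $j$ such that $\al^j\neq0$ on $\hat V$. We also see that
\begin{equation}\label{null}
\nd(\al_I,V)<|I|\quad\Longrightarrow\quad\prod_{i\in I}\al_i=0\ \text{ on }\hat V.
\end{equation}

Let $M=\bigoplus_kM^k$ be a finite dimensional graded $\C[\al]$-module, with $\al$ of degree two. It is a direct sum of \emph{strings} $\langle x,\al x,\dots,\al^ex\rangle$, where $x\in M^a$, $\al^ex\neq0$ and $\al^{e+1}x=0$. We call $a+e$ the \emph{centre} of the string. Define
\begin{equation}\label{def P}
P_sM:=\sum_{a\leq s}\C[\al]\cdot\ker\big(\al^{s-a+1}\,|\,M^a\big),\qquad G_sM:=P_sM/P_{s-1}M.
\end{equation}
Let $G_s^kM$ be the part of degree $k$, and let $N\colon G^k_sM\to G_s^{k+2}M$ be induced by $\al$. If $\al$ is a real $(1,1)$-class on $Y$ and $M=H^*(Y)$, we write $P_s(Y)$, $G_s(Y)$ and $G(Y):=\bigoplus_sG_s(Y)$. These spaces inherit the Hodge decomposition and complex conjugation.

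\begin{prop}\label{filtration}
The following hold.
\begin{enumerate}
\item In any decomposition into strings, $P_sM$ is the sum of the strings of centre at most $s$. In particular $N^j\colon G_s^{s-j}M\to G_s^{s+j}M$ is bijective for $j\geq0$.
\item A $\C[\al]$-linear map of degree $r$ sends $P_s$ into $P_{s+r}$.
\item For the Poincar\'e pairing, $P_s(Y)^\perp=P_{2m-s-1}(Y)$. Hence $G_s(Y)$ is dual to $G_{2m-s}(Y)$.
\item If $\mu\colon Y'\to Y$ is a modification with $Y'$ smooth, then $\mu^*\colon G_s(Y)\to G_s(Y')$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A string of centre at most $s$ lies in $P_sM$ by definition. Conversely, let $y\in M^a$ satisfy $\al^{s-a+1}y=0$ with $a\leq s$. Suppose that $y$ has a nonzero component in a string of centre $s'$ starting in degree $a'\leq a$. That string ends in degree $2s'-a'$. So $a+2(s-a+1)>2s'-a'\geq2s'-a$, which gives $s'\leq s$.

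(2) This is immediate from \eqref{def P}.

(3) Poincar\'e duality identifies $H^*(Y)$ with its dual module, and the dual of a string of centre $s$ has centre $2m-s$. Now apply (1).

(4) The map $\mu_*$ is $\C[\al]$-linear of degree zero, and $\mu_*\mu^*$ is the identity.
\end{proof}

By (1), $W_j:=\bigoplus_k(P_{k+j}M\cap M^k)$ is the monodromy weight filtration of $\al$, centred at zero. By (2), every $\xi\in H^2(Y)$ induces a map
\[
L_\xi\colon G_s^k(Y)\longrightarrow G_{s+2}^{k+2}(Y)
\]
commuting with $N$. Note that $L_\al=0$, because $\al P_s\subset P_s$.

We quote two results from Hodge theory.

\begin{prop}[\cite{CK82}, \cite{CKS87}, \cite{KK87}]\label{CKS}
Write $H:=H^*(Y)$.
\begin{enumerate}
\item If $\al$ is nef and $\ka$ is K\"ahler, then $L_\ka^l\colon G_{m-l}(Y)\to G_{m+l}(Y)$ is bijective for all $l\geq0$.
\item Let $\al_1,\dots,\al_d$ be nef, let $W$ be the monodromy weight filtration of their sum, and put $\Pi_J:=\prod_{j\in J}\al_j$. Consider the complex
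\[
K^p:=\bigoplus_{|J|=p}\Pi_JH\otimes e_J\subset H\otimes\Lambda^p\C^d
\]
with differential $\sum_j\al_j\otimes(e_j\wedge\cdot\,)$. Every cocycle in $K^p$ is cohomologous to one in $\bigoplus_{|J|=p}\Pi_JW_p\otimes e_J$.
\end{enumerate}
\end{prop}

These results are stated in the references for nilpotent orbits, and we recall the translation. The classical Lefschetz theorems say that $H$, with the filtration $F^p=\bigoplus_{a\leq m-p}H^{a,\bullet}$ and the Poincar\'e pairing twisted by signs, is a mixed Hodge structure split over $\R$ and polarized by every K\"ahler class (see \cite{Cat08}). Hence $\exp(\ii\ka)F$ is a polarized Hodge structure for every K\"ahler class $\ka$ \cite[Lemma 3.12]{CKS86}. Therefore
\[
\exp(z_1\al+z_2\ka)F\qquad\text{and}\qquad\exp\Big(\sum_jz_j\al_j\Big)\exp(\ii\ka)F
\]
are nilpotent orbits. For the first, \cite[Theorem 3.3]{CK82} says that the weight filtration of $\al+\ka$, which is the filtration by degree, is the weight filtration of $\ka$ relative to that of $\al$. This is (1). Statement (2) is the purity theorem \cite[(1.13)]{CKS87} for the second orbit.

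\begin{lem}\label{pure to mixed}
Let $\al_1,\dots,\al_d$ be nef classes on $Y$, and let $P^I$ be the filtration defined by $\al_I$. Then
\[
\ker\big(\al_1\cdots\al_d\,|\,H^k(Y)\big)\subset\sum_{I\neq\emptyset}P^I_{k+|I|-1}(Y)\cap H^k(Y).
\]
\end{lem}

\begin{proof}
For $d=1$ this follows from \eqref{def P}. Let $d\geq2$ and put $\Omega_j:=\prod_{i\neq j}\al_i$. Choose the basis $e^j$ of $\Lambda^{d-1}\C^d$ with $e_i\wedge e^j=\delta_{ij}\,e_1\wedge\dots\wedge e_d$. The map $v\otimes e_J\mapsto\Pi_Jv\otimes e_J$ is a surjection of complexes from $H\otimes\Lambda^\bullet\C^d$, with differential $(\sum_je_j)\wedge\cdot\,$, onto $K^\bullet$. So every coboundary in $K^{d-1}$ has the form $\sum_j\Omega_ju_j\otimes e^j$ with $\sum_ju_j=0$.

If $\al_1\cdots\al_d\ga=0$, then $\Omega_1\ga\otimes e^1$ is a cocycle. By Proposition \ref{CKS} (2),
\[
\Omega_1\ga\otimes e^1=\sum_j\Omega_j(w_j+u_j)\otimes e^j,\qquad w_j\in W_{d-1},\quad\sum_ju_j=0.
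\]
Thus $\delta_{1j}\ga-w_j-u_j\in\ker\Omega_j$ for each $j$. Summing over $j$ gives $\ga\in W_{d-1}+\sum_j\ker\Omega_j$. All these subspaces are graded, and $W_{d-1}\cap H^k=P^{\{1,\dots,d\}}_{k+d-1}\cap H^k$. Induction on $d$ finishes the proof.
\end{proof}

\begin{lem}\label{limit}
Let $h_t$ be Hermitian forms on a finite dimensional space $U$, and let $A_t\colon U\to U'$ be linear maps, both continuous in $t\in[0,1)$. Assume that $h_t\geq0$ on $\ker A_t$ for $t>0$, that $A_0$ is surjective, and that $h_0$ is nondegenerate on $\ker A_0$. Then each $\ga\in\ker A_0$ is a limit of elements $\ga_t\in\ker A_t$, and $h_0$ is positive definite on $\ker A_0$.
\end{lem}

\begin{proof}
Take $\ga_t=\ga-R(A_tR)^{-1}A_t\ga$, where $R$ is a right inverse of $A_0$. It follows that $h_0\geq0$ on $\ker A_0$, and nondegeneracy makes it definite.
\end{proof}

We will use this with $U=H^{p,q}(Y)$, $p+q=k$, $h_0(\ga)=\e_{p,q}\int_Y\Omega\ga\bar\ga$ and $A_0=\xi\Omega$, for real classes $\Omega$ and $\xi$ of types $(m-k,m-k)$ and $(1,1)$. The assumptions at $t=0$ then hold provided that
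\begin{equation}\label{two degrees}
\Omega\text{ is injective on }H^k\quad\text{and}\quad\xi^2\Omega\text{ is injective on }H^{k-2}.
\end{equation}
Indeed, by Poincar\'e duality $h_0$ is then nondegenerate on $U$, and $A_0$ maps $\xi H^{p-1,q-1}$ bijectively onto $U'=H^{m-q+1,m-p+1}$. The resulting decomposition $U=\ker A_0\oplus\xi H^{p-1,q-1}$ is orthogonal for $h_0$.

We can now derive the results of the introduction from Theorem \ref{kernel}.

\begin{proof}[Proof of Theorem \ref{main}]
(2) $\Rightarrow$ (1). The class $[V]\in H^{2n-2m}(X)$ is nonzero, so $\pi_{V*}(\al^{2m-n})=\al^{2m-n}[V]\neq0$. Apply Lemma \ref{nef products} on $\hat V$.

(3) $\Rightarrow$ (2). The kernel of $\al^{n-k}$ on $H^k(X)$ is spanned by classes of pure type, and a nonzero one would violate \eqref{HR}.

(2) $\Rightarrow$ (3). Condition \eqref{two degrees} holds with $\Omega=\al^{n-k}$ and $\xi=\al$. Apply Lemma \ref{limit} to the Hodge--Riemann forms of the K\"ahler classes $\al+t\omega$.

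(1) $\Rightarrow$ (2). We have $\nd(\al,V)+2c_V\geq n$ for all $V$: this is (1) when $\dim V>n/2$, and is automatic otherwise. So the sum in Theorem \ref{kernel} is empty when $d=n-k\geq1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{defect}]
If $s$ is at most the minimum, the relevant sums in Theorem \ref{kernel} are empty. Conversely, for each $V$ the nonzero class $[V]\in H^{2c_V}(X)$ is killed by $\al^{\nd(\al,V)+1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mixed}]
(1) The image of a Gysin map is an ideal of $H^*(X)$. Hence \eqref{def P} and Theorem \ref{kernel} give
\[
P^I_s(X)\subset\sum_{\nd(\al_I,V)+2c_V\leq s}\im\pi_{V*}.
\]
Take $s=k+|I|-1$, pass to degree $k$, and apply Lemma \ref{pure to mixed}.

(2) Every $k$-deficient $V$ now has $2c_V=k$ and $\nd(\al_I,V)<|I|$ for some $I$. It contributes only the line spanned by $[V]$, and $\Omega\cdot[V]=0$ by \eqref{null}.

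(3) Bijectivity follows from (1). We check that the collection $(\al_1,\dots,\al_d,\omega,\omega)$ has no $(k-2)$-deficient subvariety. For index sets not involving $\omega$ this follows from the hypothesis. For the others the sum is K\"ahler, so $\nd+2c_V=n+c_V\geq(d+2)+(k-2)$. By (1), condition \eqref{two degrees} holds with $\xi=\omega$. The asserted positivity is known for products of K\"ahler classes \cite{DN06,Cat08}, in particular for $\prod_i(\al_i+t\omega)$ with $t>0$. Lemma \ref{limit} gives it at $t=0$.
\end{proof}

\section{The Hodge--Riemann relations on the resolution}\label{resolution}

It remains to prove Theorem \ref{kernel}. The following dual statement is better suited to induction on the dimension of subvarieties.

\begin{thm}\label{restriction}
Let $\al$ be a nef class on $X$. There is a finite family $\cS$ of subvarieties such that, for every $s$, the pull-back map
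\[
G_s(X)\longrightarrow\bigoplus_{V\in\cS,\ 2\dim V-\nd(\al,V)\geq s}G_s(\hat V)
\]
is injective.
\end{thm}

The inductive step takes place on a resolution of one subvariety. So in this section and the next two we work on a manifold $Y$ as above. We begin with the inequality through which the $J$-equation enters. For $(1,1)$-forms $\chi>0$ and $\be$, write $\tr_\chi\be:=m\,\be\wedge\chi^{m-1}/\chi^m$.

\begin{lem}\label{trace}
Let $\chi$ be a K\"ahler form and $\be$ a smooth closed semipositive $(1,1)$-form on $Y$ with $\tr_\chi\be\leq b$. Let $e:=m-p-q\geq1$, and let $x\in H^{p,q}(Y)$ satisfy $[\chi]^{e+1}x=0$. Then
\[
e\,\e_{p,q}\int_Y[\be]\,[\chi]^{e-1}x\bar x\leq b\,\e_{p,q}\int_Y[\chi]^e\,x\bar x.
\]
\end{lem}

\begin{proof}
The $\chi$-harmonic representative $u$ of $x$ satisfies $\Lambda u=0$, where $\Lambda$ is the adjoint of $\chi\wedge\cdot\,$. Weil's formula for the Hodge star operator on primitive forms gives
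\[
|u|^2\,dV=\e_{p,q}\,u\wedge\bar u\wedge\frac{\chi^e}{e!},\qquad
\langle\be\wedge u,\chi\wedge u\rangle\,dV=\e_{p,q}\,u\wedge\bar u\wedge\be\wedge\frac{\chi^{e-1}}{(e-1)!}.
\]
At a point, choose a $\chi$-orthonormal frame in which $\be$ is diagonal, with eigenvalues $\lambda_i\geq0$. The standard commutator formula \cite[Chapter VI, \S5]{Dem12} yields
\[
\langle\be\wedge u,\chi\wedge u\rangle=\langle[\Lambda,\be]u,u\rangle
=\sum_{I,J}\Big(\sum_{i=1}^m\lambda_i-\sum_{i\in I}\lambda_i-\sum_{i\in J}\lambda_i\Big)|u_{I\bar J}|^2\leq b\,|u|^2.
\]
Integrate over $Y$.
\end{proof}

Now fix a nef class $\al$ and a K\"ahler class $\ka$ on $Y$. Let $j,l\geq0$, put $k:=m-l-j$, and let $\ga\in G^k_{m-l}(Y)$ have type $(p,q)$. Choose a lift $x\in P_{m-l}(Y)\cap H^{p,q}(Y)$. For real $(1,1)$-classes $\xi_1,\dots,\xi_l$, set
\[
Q_\ga(\xi_1\cdots\xi_l):=\e_{p,q}\int_Y\al^j\,\xi_1\cdots\xi_l\,x\bar x.
\]
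By Proposition \ref{filtration} (2) and (3), this does not depend on the lift, and it vanishes if some $\xi_i$ equals $\al$. We call $\ga$ \emph{biprimitive} if $N^{j+1}\ga=0$ and $L_\ka^{l+1}\ga=0$.

\begin{prop}\label{graded HR}
Let $\ga$ be nonzero and biprimitive.
\begin{enumerate}
\item We have $Q_\ga(\ka^l)>0$.
\item Let $l\geq1$, let $\chi\in\ka$ be a K\"ahler form, and let $\be$ be a smooth closed semipositive $(1,1)$-form with $\tr_\chi\be\leq b$. Then
\[
l\,Q_\ga([\be]\,\ka^{l-1})\leq b\,Q_\ga(\ka^l).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Choose graded real sub-Hodge structures $H_s$ with $P_s=P_{s-1}\oplus H_s$, and use them to identify $H^*(Y)$ with $G(Y)$. For $0<t<1$, let $g_t$ act on $H_s$ by $t^{(s-m)/2}$. Recall that $\al P_s\subset P_s$, that $\xi P_s\subset P_{s+2}$ for $\xi\in H^2(Y)$, and that $H_s$ is orthogonal to $H_{s'}$ when $s+s'<2m$. Therefore, as $t\to0$,
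\begin{equation}\label{rescale}
g_t^{-1}\al\,g_t\to N,\qquad g_t^{-1}(t\xi)\,g_t\to L_\xi,\qquad\int_Yg_ty\cdot g_ty'\to(y,y').
\end{equation}
Here $(\cdot,\cdot)$ is the perfect pairing on $G(Y)$ that matches $G_s$ with $G_{2m-s}$. In particular $\ell_t:=g_t^{-1}(\al+t\ka)g_t$ tends to $\ell_0:=N+L_\ka$.

Give $G_s^k(Y)$ the bidegree $(k-s,s-m)$. The commuting operators $N$ and $L_\ka$ have bidegrees $(2,0)$ and $(0,2)$. By Propositions \ref{filtration} (1) and \ref{CKS} (1), they are the raising operators of a representation of $\mathfrak{sl}_2\times\mathfrak{sl}_2$ with these weights. Restricting to the diagonal $\mathfrak{sl}_2$ shows that $\ell_0$ has the hard Lefschetz property on $G(Y)$ with respect to the cohomological degree.

Put $e:=j+l=m-k$. We apply Lemma \ref{limit} on the part of type $(p,q)$, with
\[
A_t=\ell_t^{e+1},\qquad h_t(y)=\e_{p,q}\int_Y(\al+t\ka)^e\,g_ty\cdot\overline{g_ty},\qquad h_0(y)=\e_{p,q}\,(\ell_0^ey,\bar y).
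\]
The assumption for $t>0$ is the classical Hodge--Riemann relation for $\al+t\ka$. The assumptions at $t=0$ follow from the hard Lefschetz property of $\ell_0$, exactly as after \eqref{two degrees}. Since $\ga$ is biprimitive, $\ell_0^{e+1}\ga=0$. So
\[
0<h_0(\ga)=\binom el\,Q_\ga(\ka^l),
\]
which proves (1). The lemma also provides $\ga_t\to\ga$ such that $x_t:=g_t\ga_t$ is primitive for $\al+t\ka$.

For (2), let $\chi_t\in\al+t\ka$ be the sum of $(t-t^2)\chi$ and a K\"ahler form in $\al+t^2\ka$. Then $\tr_{\chi_t}(t\be)\leq b/(1-t)$. Apply Lemma \ref{trace} to $\chi_t$, $t\be$ and $x_t$, and let $t\to0$. By \eqref{rescale},
\[
e\,\e_{p,q}\big(L_{[\be]}\ell_0^{e-1}\ga,\bar\ga\big)\leq b\binom el\,Q_\ga(\ka^l).
\]
Only the component in $G_{m+l}$ pairs with $\bar\ga$. So the left side equals $e\binom{e-1}{l-1}Q_\ga([\be]\ka^{l-1})$, and the identity $e\binom{e-1}{l-1}=l\binom el$ gives (2).
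\end{proof}

\section{The mass concentration and local regularization}\label{mass}

In this section and the next, $m\geq1$, the forms $\theta$ and $\be$ are K\"ahler forms on $Y$, and
\[
b:=\frac{m\int_Y\be\wedge\theta^{m-1}}{\int_Y\theta^m}.
\]
We write $dd^c=\frac{\ii}{2\pi}\partial\bar\partial$. The $J$-equation $\tr_\chi\be=b$ need not have a smooth solution $\chi\in[\theta]$. We show that the inequality $\tr_\chi\be\leq b$ can always be achieved by a current.

Let $\Psi$ be a smooth positive definite $(m-1,m-1)$-form. At each point there are a $\be$-orthonormal frame and numbers $\psi_i>0$ such that $\chi\wedge\Psi=(\sum_i\psi_i\chi_{i\bar i})\be^m$ for every $(1,1)$-form $\chi$. Define a smooth volume form by
\begin{equation}\label{Phi}
\Phi_\be(\Psi):=\Big(\sum_i\sqrt{\psi_i}\Big)^2\be^m=\min_{\chi>0}\ (\tr_\chi\be)\,\chi\wedge\Psi.
\end{equation}
The second equality follows from the Cauchy--Schwarz inequality and $\sum_i1/\chi_{i\bar i}\leq\tr_\chi\be$. The minimum is attained at the diagonal form with entries $\psi_i^{-1/2}$. Thus $\Phi_\be(\Psi)$ is concave and homogeneous of degree one in $\Psi$, and increasing in both $\Psi$ and $\be$.

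\begin{lem}\label{current}
There is a closed positive current $T=\theta+dd^c\varphi$ such that
\begin{equation}\label{weak}
\int_YT\wedge\Psi\geq\frac1b\int_Y\Phi_\be(\Psi)
\end{equation}
for every smooth positive definite $(m-1,m-1)$-form $\Psi$.
\end{lem}

\begin{proof}
Denote the right side of \eqref{weak} by $F(\Psi)$. Suppose first that $dd^c\Psi=0$, and write $\Phi=\Phi_\be(\Psi)$. We concentrate the Monge--Amp\`ere mass according to $\Phi$: by Yau's theorem \cite{Yau78}, there is a K\"ahler form $\chi\in[\theta]$ such that $\chi^m$ is a constant multiple of $\Phi$. Then $\int_Y(\tr_\chi\be)\Phi=b\int_Y\Phi$. By \eqref{Phi} and the Cauchy--Schwarz inequality,
\[
\Big(\int_Y\Phi\Big)^2\leq\int_Y(\tr_\chi\be)\,\Phi\cdot\int_Y\chi\wedge\Psi=b\int_Y\Phi\cdot\int_Y\theta\wedge\Psi.
\]
Hence $\int_Y\theta\wedge\Psi\geq F(\Psi)$.

Let $\mathcal E$ be the Fr\'echet space of smooth real $(m-1,m-1)$-forms. We have shown that, in $\mathcal E\times\R$, the open convex set
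\[
\mathcal U:=\{(\Psi,y)\mid\Psi>0,\ y<F(\Psi)\}
\]
is disjoint from the subspace $\{(\Psi,\int_Y\theta\wedge\Psi)\mid dd^c\Psi=0\}$. By the Hahn--Banach theorem, some closed hyperplane contains this subspace and misses $\mathcal U$. It does not contain $\{0\}\times\R$, since it would then contain $\{\be^{m-1}\}\times\R$, which meets $\mathcal U$. So it is the graph of a current $T$. Since the graph misses $\mathcal U$, the current satisfies \eqref{weak}, and in particular is positive. Finally, $T-\theta$ annihilates all $dd^c$-closed forms. It is therefore closed with zero cohomology class, and the $\partial\bar\partial$-lemma provides $\varphi$.
\end{proof}

Fix $\delta\in(0,1)$. Choose finitely many triples of concentric coordinate balls $B_j''\Subset B_j'\Subset B_j$ such that the $B_j''$ cover $Y$. We take them so small that, on a neighborhood of $\overline{B_j}$,
\[
\be_j:=dd^c|z|^2\leq\be\leq(1+\delta)\be_j,\qquad\theta=dd^cq_j
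\]
with $q_j$ smooth. The function $u_j:=q_j+\varphi$ is a plurisubharmonic potential of $T$. Let $u_j^{(\rho)}$ be its convolution with a radial mollifier of small radius $\rho$. These functions decrease to $u_j$ near $\overline{B_j}$ as $\rho\to0$.

\begin{lem}\label{mollify}
The form $S:=dd^cu_j^{(\rho)}$ is positive definite near $\overline{B_j}$ and satisfies $\tr_S\be_j\leq b$.
\end{lem}

\begin{proof}
Fix a point $x$ and a positive definite $(m-1,m-1)$-form $\Psi$ with constant coefficients. Let $\zeta$ be the mollifier centred at $x$. Apply \eqref{weak} to $\zeta\Psi+\e\be^{m-1}$, use the monotonicity of $\Phi$, and let $\e\to0$. This gives $S(x)\wedge\Psi\geq b^{-1}\Phi_{\be_j}(\Psi)$.

Let $\lambda_i\geq0$ be the eigenvalues of $S(x)$ with respect to $\be_j$. In the corresponding frame, choose $\psi_i=(\lambda_i+\e)^{-2}$. Then
\[
\sum_i\frac1{\lambda_i+\e}\geq\sum_i\psi_i\lambda_i\geq\frac1b\Big(\sum_i\frac1{\lambda_i+\e}\Big)^2.
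\]
So $\sum_i(\lambda_i+\e)^{-1}\leq b$ for every $\e>0$.
\end{proof}

To obtain analytic singularities we use Bergman kernels, following \cite{Dem92}, \cite{Liu26} and \cite[Section 3]{CLNQ26}. For a positive integer $r$ and $x\in B_j$, put
\[
K_j(x):=\sup\Big\{|f(x)|^2\Bigm|f\in\mathcal O(B_j),\ \int_{B_j}|f|^2e^{-ru_j}\leq1\Big\},\qquad v_j:=\frac1r\log K_j-q_j,
\]
where integrals are taken with respect to Lebesgue measure. Then $K_j=\sum_a|\sigma_a|^2$ for an orthonormal basis $(\sigma_a)$ of the weighted Bergman space. By Nadel's theorem \cite{Nad90}, the multiplier ideal sheaf $\cI(r\varphi)$ is a nonzero coherent ideal on $Y$, and the $\sigma_a$ generate it on $B_j$. Let $Z_r$ be its zero set. The function $v_j$ is smooth on $B_j\setminus Z_r$.

\begin{lem}\label{Bergman}
The functions $v_j$ have the following properties.
\begin{enumerate}
\item On $B_j\setminus Z_r$, the form $S_j:=\theta+dd^cv_j$ is positive definite and $\tr_{S_j}\be\leq(1+\delta)b$.
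\item There is a constant $C$ independent of $r$ such that $|v_i-v_j|\leq C/r$ on $(B_i'\cap B_j')\setminus Z_r$ for all $i,j$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) First replace $u_j$ by $u:=u_j^{(\rho)}$, and denote the resulting kernel by $K^{(\rho)}$. Fix $x\in B_j$. Let $f$ be the extremal function at $x$. Thus $\|f\|=1$, $|f(x)|^2=K^{(\rho)}(x)$, and $f$ is orthogonal to the holomorphic functions vanishing at $x$. Put $w:=z_a-x_a$ for some $1\leq a\leq m$. For every $g$ in the Bergman space we have $\langle g,\bar wf\rangle=\langle wg,f\rangle=0$. So $\bar wf$ is the solution of least norm of $\bar\partial(\cdot)=f\,d\bar z_a$, and H\"ormander's estimate gives
\[
\|wf\|^2=\|\bar wf\|^2\leq\frac1r\int_{B_j}u^{a\bar a}|f|^2e^{-ru}=:\frac{I_a}r.
\]
Here $(u^{a\bar a'})$ is the inverse of the complex Hessian of $u$. By Lemma \ref{mollify}, $\sum_aI_a\leq b$.

Let $h$ be the complex Hessian of $r^{-1}\log K^{(\rho)}$ at $x$. For a tangent vector $\tau$, the extremal characterization of the Bergman metric gives
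\[
r\,h(\tau,\bar\tau)=\sup_{g\neq0,\ g(x)=0}\frac{|dg_x(\tau)|^2}{K^{(\rho)}(x)\|g\|^2}\geq\frac{|\tau_a|^2}{\|wf\|^2}.
\]
So $|\tau_a|^2\leq I_a\,h(\tau,\bar\tau)$ for all $a$ and $\tau$. This means that $h>0$ and $h^{a\bar a}\leq I_a$. Hence $\tr(h^{-1})\leq b$.

As $\rho\to0$ the weights increase, and $K^{(\rho)}$ decreases to a limit which is at least $K_j$. The limit equals $K_j$: by Montel's theorem and monotone convergence, the extremal functions at $x$ subconverge to a function of norm at most one for the weight $e^{-ru_j}$. The kernels in two variables are locally uniformly bounded, holomorphic in the first variable and antiholomorphic in the second, and they converge on the diagonal. So they converge locally with all derivatives. The set $\{h>0\mid\tr(h^{-1})\leq b\}$ is closed in the space of Hermitian matrices. Therefore $S_j>0$ and $\tr_{S_j}\be_j\leq b$ wherever $K_j>0$. Since $\be\leq(1+\delta)\be_j$, this proves (1).

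(2) There is $\rho_0>0$ such that, for every $x\in B_i'\cap B_j'$, the ball $B(x,\rho_0)$ in the coordinates of $B_j$ lies in $B_i\cap B_j$. On this ball, $q_j-q_i=2\,\mathrm{Re}\,g$ for a holomorphic function $g$. Let $f\in\mathcal O(B_i)$ have norm one, and put $f_1:=fe^{rg}$. Then $|f_1|^2e^{-ru_j}=|f|^2e^{-ru_i}$.

Take a cut-off function $\zeta$ supported in $B(x,\rho_0)$ and equal to one on $B(x,\rho_0/2)$. Solve $\bar\partial w=f_1\bar\partial\zeta$ on $B_j$ with H\"ormander's estimate for the weight $ru_j+m\log|z-x|^2+|z|^2$. The logarithmic pole forces $w(x)=0$. So $\zeta f_1-w$ is holomorphic on $B_j$ and takes the value $f_1(x)$ at $x$. Its squared norm is at most a constant $e^C$ independent of $r$ and $x$. Taking the supremum over $f$, we obtain
\[
K_j(x)e^{-rq_j(x)}\geq e^{-C}K_i(x)e^{-rq_i(x)}.
\]
Exchanging $i$ and $j$ gives (2).
\end{proof}

\section{Gluing construction}\label{gluing}

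We now patch the functions $v_j$ and resolve their poles.

\begin{thm}\label{subsolution}
Let $b'>b$. There exist a modification $\mu\colon Y'\to Y$ with $Y'$ compact K\"ahler, finitely many smooth prime divisors $E_i\subset Y'$, numbers $a_i\geq0$, and a K\"ahler form
\[
\chi\in\mu^*[\theta]-\sum_ia_i[E_i]
\]
such that $\tr_\chi\mu^*\be\leq b'$ on $Y'$.
\end{thm}

\begin{proof}
Choose $\delta$ in Section \ref{mass} so that $(1+\delta)(1-\delta)^{-2}b\leq b'$. Let $\tau_j$ be a smooth function on $B_j$ which equals $0$ on $B_j''$ and $-1$ near $\partial B_j'$. Put
\[
\tilde v_j:=v_j+\frac{C+3}r\,\tau_j.
\]
Lemma \ref{Bergman} (1) implies $S_j\geq\be/((1+\delta)b)$. Hence we can fix $r$ so large that $\theta+dd^c\tilde v_j\geq(1-\delta)S_j$ on $B_j'\setminus Z_r$ for all $j$.

For $x\notin Z_r$, let $\psi(x)$ be the regularized maximum, with parameter $1/r$, of the numbers $\tilde v_j(x)$ with $x\in B_j'$ (see \cite[Chapter I, Lemma 5.18]{Dem12}). A point of $\partial B_j'$ lies in some $B_i''$, and near it $\tilde v_j\leq\tilde v_i-3/r$ on $B'_j\setminus Z_r$ by Lemma \ref{Bergman} (2). So $\tilde v_j$ does not contribute there, and $\psi$ is smooth on $Y\setminus Z_r$.

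The regularized maximum is convex and increasing, and it commutes with adding the same number to all its arguments. So at each point $S:=\theta+dd^c\psi$ dominates a convex combination of the forms $\theta+dd^c\tilde v_j$. The function $S\mapsto\tr_S\be$ is convex and decreasing on positive forms. Therefore
\begin{equation}\label{glued}
S>0,\qquad\tr_S\be\leq\frac{1+\delta}{1-\delta}\,b\qquad\text{on }Y\setminus Z_r.
\end{equation}

By Hironaka's theorem there is a composition $\mu\colon Y'\to Y$ of blow-ups with smooth centres such that $\cI(r\varphi)\mathcal O_{Y'}=\mathcal O_{Y'}(-D)$, where $D$ and the exceptional divisor together have simple normal crossing support. Let $f_D$ be a local monomial equation of $D$. The holomorphic map $(\sigma_a\circ\mu)_a$, with values in $\ell^2$, is $f_D$ times a holomorphic map without zeros. So $\mu^*\tilde v_j-r^{-1}\log|f_D|^2$ is smooth. The inequalities used in the gluing extend by continuity to these smooth functions. Hence $\mu^*\psi-r^{-1}\log|f_D|^2$ is smooth as well. By the Poincar\'e--Lelong formula, $\mu^*S$ extends to a smooth closed semipositive form $\chi_0$ in the class $\mu^*[\theta]-r^{-1}[D]$.

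Since $\mu$ is a composition of blow-ups with smooth centres, there is an effective exceptional real divisor $D'$ such that $\mu^*[\theta]-[D']$ contains a K\"ahler form $\chi_1$. Put
\[
\chi:=(1-\delta)\chi_0+\delta\chi_1,\qquad\sum_ia_iE_i:=(1-\delta)r^{-1}D+\delta D'.
\]
By \eqref{glued}, $\tr_\chi\mu^*\be\leq b'$ on a dense open set, hence everywhere.
\end{proof}

\section{Completion of the proof of Theorem \ref{kernel}}\label{completion}

Combining Theorem \ref{subsolution} with Proposition \ref{graded HR} gives the inductive step.

\begin{prop}\label{generic}
Let $m\geq1$, let $\al$ be a nef class on $Y$, and put $\nu:=\nd(\al,Y)$. There exist a modification $\mu\colon Y'\to Y$ with $Y'$ compact K\"ahler and finitely many smooth prime divisors $E_i\subset Y'$ such that the restriction map
\[
G_s(Y')\longrightarrow\bigoplus_iG_s(E_i)
\]
is injective for every $s>2m-\nu$.
\end{prop}

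\begin{proof}
Let $\omega_Y$ be a K\"ahler form on $Y$. The polynomial $\eta\mapsto\int_Y(\al+\eta[\omega_Y])^m$ vanishes to order exactly $m-\nu$ at zero. Taking its logarithmic derivative, we find
\[
\frac{m\int_Y\eta[\omega_Y]\,(\al+\eta[\omega_Y])^{m-1}}{\int_Y(\al+\eta[\omega_Y])^m}\longrightarrow m-\nu\qquad\text{as }\eta\to0.
\]
Fix $\eta>0$ for which this ratio is less than $b':=m-\nu+\frac12$. Apply Theorem \ref{subsolution} to a K\"ahler form in $\al+\eta[\omega_Y]$ and the form $\eta\omega_Y$. Writing $\be:=\eta\mu^*\omega_Y$, we obtain a K\"ahler form $\chi$ on $Y'$ with
\begin{equation}\label{decomposition}
\ka:=[\chi]=\al+[\be]-\sum_ia_i[E_i],\qquad a_i\geq0,\qquad\tr_\chi\be\leq b'.
\end{equation}

Let $\mathcal K$ be the kernel of $G(Y')\to\bigoplus_iG(E_i)$. It is graded by $s$ and by Hodge type, and it is stable under $N$ and $L_\ka$. Suppose that $\mathcal K\cap G_s(Y')\neq0$ for some $s>2m-\nu$. The commuting nilpotent operators $N$ and $L_\ka$ do not decrease $s$. Applying them repeatedly, we find a nonzero element of pure type
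\[
y\in\mathcal K\cap G_{m+l}^{m+l+j}(Y'),\qquad l\geq m-\nu+1,\qquad Ny=L_\ka y=0.
\]
Here $j\geq0$, because $N$ is injective on $G_s^k$ for $k<s$.

By Propositions \ref{filtration} (1) and \ref{CKS} (1), we can write $y=N^jL_\ka^l\ga$, where $\ga\in G^{m-l-j}_{m-l}(Y')$ is nonzero and of pure type. We claim that $\ga$ is biprimitive. From $L_\ka^lN^{j+1}\ga=0$ and the injectivity of $L_\ka^l$ on $G_{m-l}$ we get $N^{j+1}\ga=0$. From $N^jL_\ka^{l+1}\ga=0$ and the injectivity of $N^j$ on each $G_s^{s-j}$ we get $L_\ka^{l+1}\ga=0$.

Let $\ga_i\in G^{m-l-j}_{m-l}(E_i)$ be the restriction of $\ga$. Since $m-l=\dim E_i-(l-1)$, the relevant pair of indices on $E_i$ is $(j,l-1)$. Clearly $N^{j+1}\ga_i=0$. Since $y\in\mathcal K$, we have $N^jL_\ka^l\ga_i=0$, and so $L_\ka^l\ga_i=0$ by Proposition \ref{filtration} (1) on $E_i$. Thus $\ga_i$ is biprimitive on $E_i$. Proposition \ref{graded HR} (1) on $E_i$ gives
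\[
Q_\ga([E_i]\,\ka^{l-1})=Q_{\ga_i}(\ka^{l-1})\geq0.
\]

Now expand one factor $\ka$ by means of \eqref{decomposition}. Using $Q_\ga(\al\,\ka^{l-1})=0$ and Proposition \ref{graded HR} (2), we obtain
\[
Q_\ga(\ka^l)=Q_\ga([\be]\,\ka^{l-1})-\sum_ia_i\,Q_\ga([E_i]\,\ka^{l-1})\leq\frac{b'}l\,Q_\ga(\ka^l).
\]
This is impossible, since $Q_\ga(\ka^l)>0$ and $b'<l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{restriction}]
We build $\cS$ recursively, starting with $X$. Whenever $V\in\cS$ has positive dimension, apply Proposition \ref{generic} to $\hat V$. This gives a modification $V'\to\hat V$ and divisors $E_i\subset V'$, and we add the images of the $E_i$ in $X$ to $\cS$. These images have dimension less than $\dim V$, so $\cS$ is finite.

Let $\ga\in G_s(X)$ lie in the kernel of the map in the theorem. We prove by induction on $\dim V$ that $\pi_V^*\ga=0$ in $G_s(\hat V)$ for all $V\in\cS$. The case $V=X$ is the assertion.

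If $2\dim V-\nd(\al,V)\geq s$, this holds by assumption. So let $s>2\dim V-\nd(\al,V)$. If $V$ is a point, then $s>0$ and $G_s(\hat V)=0$. Otherwise, let $f_i\colon E_i\to X$ be the natural map, with image $W\in\cS$. By induction, $\pi_W^*\ga=0$. Resolving the indeterminacy of $\pi_W^{-1}\circ f_i$ gives a smooth modification $E_i'\to E_i$ whose map to $X$ factors through $\hat W$. Hence $\ga$ pulls back to zero in $G_s(E_i')$, and $f_i^*\ga=0$ by Proposition \ref{filtration} (4).

Since $\nd(\al,\hat V)=\nd(\al,V)$, Proposition \ref{generic} now shows that $\ga$ pulls back to zero in $G_s(V')$. By Proposition \ref{filtration} (4) again, $\pi_V^*\ga=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
The inclusion $\supset$ follows from the projection formula. For the converse, put $s:=k+d-1$ and $M:=H^*(X)$. Let $M'$ be the direct sum of the modules $H^*(\hat V)$, with degrees raised by $2c_V$, over all $V\in\cS$ with $\nd(\al,V)+2c_V\leq s$. The Gysin maps define a $\C[\al]$-linear map $\pi\colon M'\to M$ of degree zero.

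The inequality $2\dim V-\nd(\al,V)\geq2n-s'$ is equivalent to $\nd(\al,V)+2c_V\leq s'$. So, by Proposition \ref{filtration} (3), the transpose of Theorem \ref{restriction} for the index $2n-s'$ shows that
\begin{equation}\label{surjective}
\pi\colon G_{s'}M'\longrightarrow G_{s'}M\quad\text{is surjective for every }s'\leq s.
\end{equation}

Decompose $M$ and $M'$ into strings. Let $x\in M^a$ be the generator of one of the strings of $M$ with centre $s'=a+e\leq s$. By \eqref{surjective}, the class of $x$ in $G^a_{s'}M$ can be written as $\pi(y_0+Ny_1)$. Here $y_1\in G_{s'}^{a-2}M'$, and $y_0$ is the class of a linear combination $x'$ of generators of degree $a$ of strings of centre $s'$ in $M'$. In particular $\al^{e+1}x'=0$. Applying $N^{e+1}$ gives $N^{e+2}\pi(y_1)=0$, so $\pi(y_1)=0$ by Proposition \ref{filtration} (1). Thus $\pi(x')\equiv x$ modulo $P_{s'-1}M$.

The assignments $x\mapsto x'$ define a $\C[\al]$-linear map $\sigma\colon P_sM\to M'$ of degree zero. The composition $\pi\sigma$ maps $P_sM$ to itself and induces the identity on each $G_{s'}M$ with $s'\leq s$. Hence it is an automorphism of $P_sM$.

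Finally, let $\ga\in H^k(X)$ satisfy $\al^d\ga=0$. Then $\ga\in P_sM$ by \eqref{def P}. The element $\ga':=\sigma(\pi\sigma)^{-1}\ga$ has degree $k$, is killed by $\al^d$, and satisfies $\pi(\ga')=\ga$. Its components lie in the spaces $\ker(\al^d\,|\,H^{k-2c_V}(\hat V))$, which vanish unless $2c_V\leq k$. This proves Theorem \ref{kernel}, and with it Theorem \ref{main} and Corollaries \ref{defect} and \ref{mixed}.
\end{proof}

\end{document}
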